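# The Berezin–Li–Yau inequality holds for every planar magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet eigenvalues of the magnetic Laplacian on an open set $\Omega\subset\mathbb R^2$ satisfy $\lambda_1+\dots+\lambda_N\ge 2\pi N^2/|\Omega|$ for every magnetic field. The constant is sharp. It was previously known for constant fields. This determines the optimal field-independent constant for Riesz means of every order, and proves a conjecture of Frank and Hansson. We also show that the Landau-level counting bound of Frank, Loss and Weidl, known for tiling domains and the disk, holds on all simply connected domains and fails on some multiply connected ones.

## 1. Results

Let $\Omega\subset\mathbb R^2$ be open with $0<|\Omega|<\infty$, and let $A\in L^2_{\rm loc}(\Omega;\mathbb R^2)$. Put
$$\Pi_a=-i\partial_a-A_a,\qquad q[u]=\|\Pi_1u\|^2+\|\Pi_2u\|^2,\qquad u\in C_c^\infty(\Omega).$$
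The closure of $q$ defines the Dirichlet magnetic Laplacian $H$. Its eigenvalues are $\lambda_1\le\lambda_2\le\cdots$. Inner products are antilinear in the first argument, and $x_\pm=\max(\pm x,0)$.

For $\gamma\ge0$, let $R_\gamma$ be the smallest constant such that
$$\sum_{\lambda_j<\Lambda}(\Lambda-\lambda_j)^\gamma\le R_\gamma\,\frac{|\Omega|\,\Lambda^{\gamma+1}}{4\pi(\gamma+1)}\tag{1}$$
for all $\Omega$, all $A$ and all $\Lambda>0$. Weyl's law gives $R_\gamma\ge1$.

### What was known

- For $A=0$ and $\gamma\ge1$, (1) holds with constant $1$, by Berezin [2] and Li–Yau [10].
- Erdős, Loss and Vougalter [4] extended this in 2000 to constant magnetic fields.
- For arbitrary fields, Laptev and Weidl [9] proved $R_\gamma=1$ for $\gamma\ge3/2$.
- For $\gamma<3/2$, the best general bound I know of is $R_\gamma\le(5/3)^{3/2}(\gamma/(\gamma+1))^\gamma$; see [5, 6]. It gives $R_1\le1.0758\ldots$ and $R_0\le2.152$. The recent Lieb–Thirring bound of Read and Schulz [13] has the larger factor $2/\sqrt3$ at $\gamma=1$.
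- For $0\le\gamma<1$, Frank, Loss and Weidl [6] showed that the optimal constant among constant fields is $2(\gamma/(\gamma+1))^\gamma$, with $0^0=1$.
- For one Aharonov–Bohm flux, Frank and Hansson [5] obtained the constant $1.0224$ at $\gamma=1$. They conjectured the constant $1$ for $\gamma\ge1$.

The proof in [4] rests on a pointwise bound for the diagonal of the kernel of $(\Lambda-H)_+$ in the whole plane. That bound is false for general fields [5], so a different argument is needed.

### What is new

**Theorem 1.** *For every $\Omega$ and $A$ as above, every $N\ge1$ and every $\Lambda>0$,*
$$\sum_{j=1}^N\lambda_j\ge\frac{2\pi N^2}{|\Omega|},\qquad\qquad\sum_j(\Lambda-\lambda_j)_+\le\frac{|\Omega|\Lambda^2}{8\pi}.$$

**Corollary 2.** *The optimal constants in (1) are*
$$R_\gamma=1\quad(\gamma\ge1),\qquad\qquad R_\gamma=2\Big(\frac{\gamma}{\gamma+1}\Big)^\gamma\quad(0\le\gamma<1).$$

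Nothing is assumed about the sign or regularity of the field, or about the topology of $\Omega$. Aharonov–Bohm potentials are covered by deleting their poles from $\Omega$, so the conjecture of [5] follows. The corresponding problem in dimensions $d\ge3$ is not settled here.

The second theorem concerns individual eigenvalues in a constant field $B>0$, with $A=\frac B2(-x_2,x_1)$. Frank, Loss and Weidl [6] proved for tiling domains that
$$\#\{j:\lambda_j<(2\nu+1)B\}\le\nu\,\frac{B|\Omega|}{2\pi},\qquad\nu=0,1,2,\dots\tag{2}$$
This is the magnetic analogue of Pólya's inequality. Baur [1] recently asked whether it holds beyond tiling domains and proved it for the disk, the first non-tiling example.

**Theorem 3.** *Inequality (2) holds for every simply connected domain of finite area. For every $B>0$ it fails, with $\nu=1$, on some bounded, finitely connected domain.*

Taking $B=\Lambda/(2\nu+1)$ and $\nu\to\infty$ in (2) gives Pólya's inequality for the ordinary Laplacian on simply connected domains. That limiting statement is due to Tang and Wang [14], in strict form for bounded domains. I do not use their result and have not compared the two proofs.

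## 2. A parallel with the magnetic Weyl calculus

Măntoiu and Purice [11] base the magnetic Weyl calculus on the commutation relations of the kinetic momenta $\Pi$, rather than on the substitution $p\mapsto p-A(x)$ in a symbol. The field then enters only through parallel transport along segments and the flux those segments enclose. The remaining relation,
$$(\Pi_a-k_a)\,e^{ik\cdot x}=e^{ik\cdot x}\,\Pi_a,\tag{3}$$
is the same for all fields. In particular, momentum derivatives are derivations of the magnetic Moyal product $\circ^B$. The momentum integral of such a derivative is a term at infinity, which does not depend on $B$.

Here is a formal analogue, in this calculus, of the identity used for Theorem 1. Let $w=p_1+ip_2$, and let $r_+$ and $r_-$ be the $\circ^B$-inverses of $\bar w\circ^Bw+\eta$ and $w\circ^B\bar w+\eta$. Then
$$\partial_{\bar w}(\bar w\circ^Br_-)=\eta\,r_+\circ^Br_-,\qquad\text{so}\qquad\int r_+\circ^Br_-\,dp=\frac\pi\eta\quad\text{for every }B.$$
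This is an exact sum rule for the two Pauli operators $H\mp B$, whose average is $H$.

Section 3 proves this sum rule for matrices and compares it with the average. Section 4 uses (3) to pass from matrices to $H$. Section 5 proves Theorem 3 with a matrix-valued gauge choice that resembles the construction in [11]: we transport along segments, after which only the flux remains. The formal calculation above is not used in any proof.

## 3. A matrix inequality

**Theorem 4.** *For Hermitian $n\times n$ matrices $X_1,X_2$ and $\Lambda>0$,*
$$\int_{\mathbb R^2}\operatorname{tr}\big(\Lambda-(X_1-k_1)^2-(X_2-k_2)^2\big)_+\,dk\le\frac{\pi n\Lambda^2}{2}.$$

Equality holds when $X_1$ and $X_2$ commute.

Let $S,T$ be Hermitian matrices with orthonormal eigenbases $Su_i=s_iu_i$ and $Tv_j=t_jv_j$. Define a positive measure $\mu_{S,T}$ of mass $n$ by
$$\int g\,d\mu_{S,T}=\sum_{i,j}|\langle u_i,v_j\rangle|^2\int_0^1g\big((1-\tau)s_i+\tau t_j\big)\,d\tau .$$
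For polynomial $g$, this is a linear combination of the traces $\operatorname{tr}S^aT^b$. By polynomial approximation, for every continuous $g$ it is independent of the chosen bases and continuous in $(S,T)$.

The proof of the next lemma adapts an argument of Nussbaum and Szkoła [12] from quantum hypothesis testing. A harmonic-mean form of their bound appears in [15].

**Lemma 5.** $\displaystyle\operatorname{tr}\Big(\Lambda-\frac{S+T}2\Big)_+\le\int(\Lambda-t)_+\,d\mu_{S,T}(t).$

*Proof.* Let $P$ be the projection onto the positive spectral subspace of $\Lambda-(S+T)/2$. Put
$$a_i=\Lambda-s_i,\qquad b_j=\Lambda-t_j,$$
$$x_{ij}=\langle u_i,Pv_j\rangle,\qquad y_{ij}=\langle u_i,(1-P)v_j\rangle,\qquad c_{ij}=x_{ij}+y_{ij}=\langle u_i,v_j\rangle .$$
Let $L$ be the left side of the lemma. By Parseval's identity,
$$2L=\operatorname{tr}P(\Lambda-S)+\operatorname{tr}P(\Lambda-T)=\sum_{i,j}(a_i+b_j)|x_{ij}|^2 .$$
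Parseval also shows that every row and every column of the array $|c_{ij}|^2-|x_{ij}|^2-|y_{ij}|^2$ sums to zero. Hence, with $p_{ij}=(a_i)_++(b_j)_+$ and $m_{ij}=(a_i)_-+(b_j)_-$,
$$2L=\sum_{i,j}\Big(p_{ij}|c_{ij}|^2-m_{ij}|x_{ij}|^2-p_{ij}|y_{ij}|^2\Big).$$
For $p,m\ge0$, Cauchy–Schwarz gives $m|x|^2+p|y|^2\ge\frac{pm}{p+m}|x+y|^2$. Here and below, fractions are read as $0$ when $p=m=0$. Therefore
$$L\le\sum_{i,j}|c_{ij}|^2\,\frac{p_{ij}^2}{2(p_{ij}+m_{ij})}.$$
Finally,
$$\int_0^1\big((1-\tau)a+\tau b\big)_+\,d\tau=\frac{(a_++b_+)^2}{2(|a|+|b|)},$$
as one checks separately for equal and for opposite signs. ∎

The derivative formula in the next proof is familiar from the theory of the Brown measure; see [7].

**Lemma 6 (sum rule).** *Let $D$ be any complex $n\times n$ matrix. Put $D_z=D-z$ and $\mu_z=\mu_{D_z^*D_z,\,D_zD_z^*}$. Then the measure $\bar\mu=\int_{\mathbb C}\mu_z\,d^2z$ equals $\pi n$ times Lebesgue measure on $[0,\infty)$.*

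*Proof.* Each $\mu_z$ is supported in $[0,\infty)$. Fix $\eta>0$ and put
$$G_+=(D_z^*D_z+\eta)^{-1},\qquad G_-=(D_zD_z^*+\eta)^{-1}.$$
Since $\int_0^1((1-\tau)s+\tau t+\eta)^{-2}d\tau=(s+\eta)^{-1}(t+\eta)^{-1}$, we have
$$\int\frac{d\mu_z(t)}{(t+\eta)^2}=\operatorname{tr}G_+G_-.$$
Consider the smooth function $h(z)=\operatorname{tr}D_z^*G_-$. We have
$$\partial_{\bar z}D_z^*=-1,\qquad\partial_{\bar z}G_-=G_-D_zG_-,\qquad D_z^*G_-D_z=1-\eta G_+ .$$
It follows that
$$\partial_{\bar z}h=-\operatorname{tr}G_-+\operatorname{tr}(D_z^*G_-D_zG_-)=-\eta\operatorname{tr}G_+G_- .$$
Moreover $h(z)=-n/z+O(|z|^{-2})$ at infinity. Stokes' theorem gives
$$\eta\int_{\mathbb C}\operatorname{tr}G_+G_-\,d^2z=-\lim_{r\to\infty}\frac1{2i}\oint_{|z|=r}h\,dz=\pi n .$$
Thus $\int(t+\eta)^{-2}d\bar\mu(t)=\pi n/\eta$ for every $\eta>0$. By Tonelli's theorem, this says
$$\int_0^\infty e^{-\eta\sigma}\Big(\sigma\int e^{-\sigma t}\,d\bar\mu(t)\Big)d\sigma=\frac{\pi n}{\eta}.$$
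Uniqueness of the Laplace transform gives $\int e^{-\sigma t}d\bar\mu(t)=\pi n/\sigma$ for almost every $\sigma>0$. By monotonicity this holds for every $\sigma>0$. A second application of uniqueness gives $d\bar\mu=\pi n\,dt$. ∎

*Proof of Theorem 4.* Take $D=X_1+iX_2$ and $z=k_1+ik_2$. Then
$$\tfrac12\big(D_z^*D_z+D_zD_z^*\big)=(X_1-k_1)^2+(X_2-k_2)^2 .$$
By Lemmas 5 and 6, the integral in the theorem is at most $\pi n\int_0^\Lambda(\Lambda-t)\,dt=\pi n\Lambda^2/2$. ∎

## 4. Proof of Theorem 1

Fix orthonormal functions $\varphi_1,\dots,\varphi_N\in C_c^\infty(\Omega)$ and put $E=\sum_jq[\varphi_j]$. We first show that all the modulated functions $e^{ik\cdot x}\varphi_j$ with $|k|\le\rho$ nearly fit into one space of the semiclassical dimension.

**Lemma 7.** *For every $\delta>0$ there are finite-dimensional spaces $V_\rho\subset C_c^\infty(\Omega)$, $\rho>0$, with the following properties.*

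1. *$\limsup_{\rho\to\infty}\rho^{-2}\dim V_\rho\le|\Omega|/(4\pi)$.*
2. *For every $|k|\le\rho$ there are orthonormal $\psi_1,\dots,\psi_N$ with $e^{ik\cdot x}\psi_j\in V_\rho$ and $\sum_jq[\psi_j]\le E+\delta$.*

*Proof.* Let $K$ be the union of the supports of the $\varphi_j$. The closed squares of a sufficiently fine grid that meet $K$ form a compact subset of $\Omega$. Their total area is therefore strictly less than $|\Omega|$. Enlarging them slightly, we cover $K$ by finitely many open squares $S_\alpha\subset\Omega$ of a common side $\ell$, with $\sum_\alpha|S_\alpha|\le|\Omega|$.

Choose $\chi_\alpha,\theta_\alpha\in C_c^\infty(S_\alpha)$ with $\sum_\alpha\chi_\alpha=1$ on $K$ and $\theta_\alpha=1$ on $\operatorname{supp}\chi_\alpha$. Put
$$\Gamma=\frac{2\pi}{\ell}\mathbb Z^2,\qquad c_{\alpha j}(\xi)=\ell^{-2}\int e^{-i\xi\cdot x}\chi_\alpha\varphi_j\,dx .$$
Expand $e^{ik\cdot x}\chi_\alpha\varphi_j$ in a Fourier series on $S_\alpha$, multiply by $e^{-ik\cdot x}\theta_\alpha$, and sum over $\alpha$. For every $k\in\mathbb R^2$ this gives
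$$\varphi_j=\sum_\alpha\sum_{p\in\Gamma}c_{\alpha j}(p-k)\,\theta_\alpha e^{i(p-k)\cdot x}.\tag{4}$$

Write $\|u\|_q^2=\|u\|^2+q[u]$. Since $A\theta_\alpha\in L^2$, we have $\|\theta_\alpha e^{i\xi\cdot x}\|_q\le C(1+|\xi|)$. The $c_{\alpha j}$ are Schwartz functions. Hence the part of (4) with $|p-k|\le r$ converges to $\varphi_j$ in $\|\cdot\|_q$ as $r\to\infty$, uniformly in $k$.

Apply Gram–Schmidt to these $N$ truncated sums. The resulting functions $\psi_j$ also converge to $\varphi_j$ in $\|\cdot\|_q$, uniformly in $k$. Fix $r$ so large that $\sum_jq[\psi_j]\le E+\delta$ for all $k$, and set
$$V_\rho=\operatorname{span}\{\theta_\alpha e^{ip\cdot x}:\ \text{all }\alpha,\ p\in\Gamma,\ |p|\le\rho+r\}.$$
Property 2 holds by construction. For each $\alpha$, the number of admissible $p$ is $(1+o(1))\ell^2\rho^2/(4\pi)$. This gives property 1. ∎

Let $P_\rho$ be the orthogonal projection of $L^2(\Omega)$ onto $V_\rho$. The operators $X_a=P_\rho\Pi_a|_{V_\rho}$ are Hermitian. For $|k|\le\rho$, take $\psi_j$ from Lemma 7 and put $w_j=e^{ik\cdot x}\psi_j\in V_\rho$. By (3),
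$$\|(X_a-k_a)w_j\|=\|P_\rho\,e^{ik\cdot x}\Pi_a\psi_j\|\le\|\Pi_a\psi_j\| .$$
The $w_j$ are orthonormal, so
$$\operatorname{tr}\Big(\Lambda-\sum_a(X_a-k_a)^2\Big)_+\ge\sum_{j=1}^N\big(\Lambda-q[\psi_j]\big)\ge N\Lambda-E-\delta .$$
Integrate over $|k|\le\rho$ and apply Theorem 4:
$$\pi\rho^2\,(N\Lambda-E-\delta)\le\frac{\pi\Lambda^2}{2}\dim V_\rho .$$
Letting $\rho\to\infty$ and then $\delta\to0$, we obtain
$$N\Lambda-\sum_{j=1}^Nq[\varphi_j]\le\frac{|\Omega|\Lambda^2}{8\pi}.\tag{5}$$
By density, (5) holds for all orthonormal families in the form domain of $H$.

The choice $\Lambda=4\pi N/|\Omega|$ gives $\sum_jq[\varphi_j]\ge2\pi N^2/|\Omega|$. In particular the min–max values of $H$ tend to infinity, so its spectrum is indeed discrete. Taking the first $N$ eigenfunctions gives the first inequality of Theorem 1. Applying (5) to all eigenfunctions with $\lambda_j<\Lambda$ gives the second. ∎

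**Remark.** The proof applies unchanged to Hermitian $m\times m$ matrix potentials, with $V_\rho\otimes\mathbb C^m$ in place of $V_\rho$. So Theorem 1 holds for non-abelian gauge fields, with $|\Omega|$ replaced by $m|\Omega|$.

*Proof of Corollary 2.* For $\gamma>1$ and $t\ge0$,
$$(\Lambda-t)_+^\gamma=\gamma(\gamma-1)\int_0^\Lambda(\mu-t)_+(\Lambda-\mu)^{\gamma-2}\,d\mu .$$
So Theorem 1 gives $R_\gamma\le1$ for all $\gamma\ge1$, and Weyl's law gives equality.

For $0\le\gamma<1$ and $t<\Lambda<\mu$, the weighted arithmetic–geometric mean inequality gives
$$(\Lambda-t)^\gamma\le\gamma^\gamma(1-\gamma)^{1-\gamma}(\mu-\Lambda)^{\gamma-1}(\mu-t).$$
Take $\mu=2\Lambda/(1+\gamma)$ and apply Theorem 1. This yields $R_\gamma\le2(\gamma/(\gamma+1))^\gamma$. By [6], that constant cannot be lowered even for constant fields. ∎

## 5. Proof of Theorem 3

### 5.1 An index bound in terms of the flux

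Let $\mathcal A_1,\mathcal A_2$ be smooth Hermitian $\nu\times\nu$ matrix functions. Put $\nabla_a=\partial_a-i\mathcal A_a$, and let $\mathcal B=i[\nabla_1,\nabla_2]$ be the curvature.

Call a pair $(\omega,\xi)$ *admissible* if $\omega=\omega_1dx_1+\omega_2dx_2$ is a $\mathbb C^\nu$-valued one-form, $\xi$ is a $\mathbb C^\nu$-valued function, both are smooth with compact support in the interior of the domain, and
$$\nabla_1\omega_2-\nabla_2\omega_1=\mathcal B\xi .$$
On admissible pairs define
$$\mathcal Q(\omega,\xi)=\int\big(\langle\xi,\mathcal B\xi\rangle-2\operatorname{Im}\langle\omega_1,\omega_2\rangle\big)\,dx .$$

**Proposition 8.** *Let $\Omega$ be simply connected and let $\mathcal B\ge0$ on $\Omega$. If $\mathcal Q$ is negative definite on a finite-dimensional complex space $\mathcal L$ of admissible pairs, then*
$$\dim\mathcal L\le\frac1{2\pi}\int_\Omega\operatorname{tr}\mathcal B\,dx .$$

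*Proof.* **Step 1: coordinates and gauge.** Under an orientation-preserving diffeomorphism, pull back $\mathcal A$ and $\omega$ as one-forms and $\xi$ as a function. Then $\mathcal B$, $\nabla_1\omega_2-\nabla_2\omega_1$ and $\operatorname{Im}\langle\omega_1,\omega_2\rangle$ are each multiplied by the Jacobian. So the statement is invariant.

The domain $\Omega$ is diffeomorphic to an open square. Restrict to a smaller closed square whose interior contains all the supports; this can only decrease $\int\operatorname{tr}\mathcal B$. We may therefore work on $[0,1]^2$, with coordinates $(s,t)$.

Choose a unitary frame by parallel transport along the top side and then along vertical segments. In this frame,
$$\nabla_2=\partial_t,\qquad\nabla_1=\partial_s\ \text{ on }\{t=1\},\qquad[\partial_t,\nabla_1]=i\mathcal B .$$

**Step 2: reduction to one dimension.** For an admissible pair put
$$F(s,t)=\int_0^t\omega_2(s,t')\,dt',\qquad f(s)=F(s,1),\qquad\sigma=\omega_1-\nabla_1F,\qquad\zeta=\xi+iF .$$
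The functions $F$ and $f$ vanish near $s=0$ and $s=1$. Admissibility gives $\partial_t\sigma=-\mathcal B\zeta$. Also $\sigma(s,0)=0$ and $\sigma(s,1)=-f'(s)$. Hence
$$f'(s)=\int_0^1\mathcal B\zeta\,dt .\tag{6}$$
Substituting $\xi=\zeta-iF$, $\omega_1=\sigma+\nabla_1F$ and $\omega_2=\partial_tF$, the integrand of $\mathcal Q$ becomes
$$\langle\zeta,\mathcal B\zeta\rangle-2\,\partial_t\operatorname{Im}\langle\sigma,F\rangle+\langle F,\mathcal BF\rangle-2\operatorname{Im}\langle\nabla_1F,\partial_tF\rangle .$$
An integration by parts in $s$ shows that
$$\frac d{dt}\int_0^1\operatorname{Im}\langle\nabla_1F,F\rangle\,ds=\int_0^1\big(2\operatorname{Im}\langle\nabla_1F,\partial_tF\rangle-\langle F,\mathcal BF\rangle\big)\,ds .$$
So the second term of the integrand contributes $2\int\operatorname{Im}\langle f',f\rangle\,ds$, and the last two contribute $-\int\operatorname{Im}\langle f',f\rangle\,ds$. Therefore
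$$\mathcal Q(\omega,\xi)=\iint\langle\zeta,\mathcal B\zeta\rangle\,ds\,dt-\int_0^1\operatorname{Im}\langle f,f'\rangle\,ds .$$

Fix $\varepsilon>0$ and put $M(s)=\varepsilon+\int_0^1\mathcal B(s,t)\,dt$. With $y=M^{-1}f'$, (6) and Cauchy–Schwarz give
$$\langle y,My\rangle=\int_0^1\langle y,\mathcal B\zeta\rangle\,dt\le\langle y,My\rangle^{1/2}\Big(\int_0^1\langle\zeta,\mathcal B\zeta\rangle\,dt\Big)^{1/2}.$$
Consequently $\mathcal Q(\omega,\xi)\ge\mathfrak a[f]-\mathfrak b[f]$, where
$$\mathfrak a[f]=\int_0^1\langle f',M^{-1}f'\rangle\,ds,\qquad\mathfrak b[f]=\int_0^1\operatorname{Im}\langle f,f'\rangle\,ds .$$
Thus the linear map $(\omega,\xi)\mapsto f$ is injective on $\mathcal L$, and $\mathfrak a-\mathfrak b$ is negative definite on its image.

**Step 3: counting eigenphases.** On $H_0^1((0,1);\mathbb C^\nu)$, the Hermitian form $\mathfrak b$ is compact relative to $\mathfrak a$. So $\dim\mathcal L$ is at most the number of its eigenvalues greater than $1$, counted with multiplicity.

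An eigenvector $f$ with eigenvalue $1/\kappa$, where $0<\kappa<1$, satisfies $(M^{-1}f')'=i\kappa f'$. Then $y=M^{-1}f'$ satisfies
$$y'=i\kappa My,\qquad y(1)-y(0)=i\kappa\big(f(1)-f(0)\big)=0,$$
and $y(0)$ determines $f$. Let $W_\kappa$ solve $W_\kappa'=i\kappa MW_\kappa$ with $W_\kappa(0)=1$, and put $U(\kappa)=W_\kappa(1)$. We have shown that
$$\dim\mathcal L\le\sum_{0<\kappa<1}\dim\ker\big(U(\kappa)-1\big).$$

The matrices $U(\kappa)$ are unitary and analytic in $\kappa$, with $U(0)=1$ and
$$-i\,U^*\frac{dU}{d\kappa}=\int_0^1W_\kappa^*MW_\kappa\,ds>0 .$$
By Rellich's theorem [8, Ch. II, §6], applied locally to a Cayley transform, the eigenvalues $e^{i\vartheta_j(\kappa)}$ and orthonormal eigenvectors can be chosen analytic, with $\vartheta_j(0)=0$. The last display then gives
$$\vartheta_j'>0,\qquad\sum_j\vartheta_j(1)=\int_0^1\operatorname{tr}M\,ds .$$
On $(0,1)$, the function $\vartheta_j$ meets $2\pi\mathbb Z$ at most $\vartheta_j(1)/(2\pi)$ times. Hence
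$$2\pi\dim\mathcal L\le\nu\varepsilon+\iint\operatorname{tr}\mathcal B\,ds\,dt .$$
Let $\varepsilon\to0$. ∎

### 5.2 Simply connected domains

For the constant field $B$ and $u\in C_c^\infty(\Omega)$,
$$\|(\Pi_1+i\Pi_2)u\|^2=q[u]-B\|u\|^2 .\tag{7}$$
This proves (2) for $\nu=0$.

For $\nu\ge1$, define $C$ on $\mathbb C^\nu$ by
$$Ce_j=\sqrt{2Bj}\;e_{j+1}\quad(j<\nu),\qquad Ce_\nu=0 .$$
Write $C=C_1+iC_2$ with $C_1,C_2$ Hermitian, and take $\mathcal A_a=A_a+C_a$. The curvature is
$$\mathcal B=B-i[C_1,C_2]=B+\tfrac12(CC^*-C^*C)=\nu B\,e_\nu e_\nu^*\ \ge0 .$$

For $u\in C_c^\infty(\Omega)$ put
$$\omega_1=ue_\nu,\qquad\omega_2=iue_\nu,\qquad\xi=-\frac{(\Pi_1+i\Pi_2)u}{\nu B}\,e_\nu .$$
Since $Ce_\nu=0$,
$$\nabla_1\omega_2-\nabla_2\omega_1=i(\nabla_1+i\nabla_2)(ue_\nu)=-\big((\Pi_1+i\Pi_2)u\big)e_\nu=\mathcal B\xi .$$
So the pair is admissible. By (7),
$$\mathcal Q(\omega,\xi)=\frac{q[u]-B\|u\|^2}{\nu B}-2\|u\|^2=\frac{q[u]-(2\nu+1)B\|u\|^2}{\nu B}.$$

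If $H$ has $N$ eigenvalues below $(2\nu+1)B$, the right side is negative definite on an $N$-dimensional subspace of $C_c^\infty(\Omega)$. Proposition 8 gives $N\le\nu B|\Omega|/(2\pi)$, which is (2).

### 5.3 Failure on perforated squares

Let $Q_L=(0,L)^2$ with $L\in\mathbb N$, and let $H_L$ be its Dirichlet magnetic Laplacian with constant field $B$. Let $\mathcal E_L$ be the spectral subspace of $H_L$ below $2B$. The Landau density of states [3, 6] gives
$$\lim_{L\to\infty}L^{-2}\dim\mathcal E_L=\frac B{2\pi}.$$

Points have zero capacity in the plane. So for any $\delta>0$ there is a smooth $\mathbb Z^2$-periodic function $0\le\chi\le1$, vanishing near the centre of each unit cell, such that $w=|\nabla\chi|^2+1-\chi^2$ has integral at most $\delta$ over a cell.

Each $u\in\mathcal E_L$ can be written $u=e^{-H_L}v$ with $\|v\|\le e^{2B}\|u\|$. Let $g$ be the free heat kernel at time $1$. The diamagnetic inequality gives $|u|\le g*|v|$, and hence $|u|^2\le g*|v|^2$. Therefore
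$$\int w|u|^2\le\|g*w\|_\infty\|v\|^2\le\varepsilon^2\|u\|^2,\qquad\varepsilon^2=c\,\delta e^{4B},$$
where $c$ is an absolute constant. It follows that
$$q[\chi u]\le(\sqrt{2B}+\varepsilon)^2\|u\|^2,\qquad\|\chi u\|^2\ge(1-\varepsilon^2)\|u\|^2 .$$
Fix $\delta$, independently of $L$, so small that $(\sqrt{2B}+\varepsilon)^2<3B(1-\varepsilon^2)$.

Choose $0<r<1/2$ such that $\chi$ vanishes near the closed disks of radius $r$ about the cell centres. Let $\Omega_L$ be $Q_L$ with these disks removed. Multiplication by $\chi$ maps $\mathcal E_L$ injectively into $H_0^1(\Omega_L)$, and the Rayleigh quotient on the image is less than $3B$.

So $\Omega_L$ has at least $(1-o(1))BL^2/(2\pi)$ eigenvalues below $3B$, while $|\Omega_L|=(1-\pi r^2)L^2$. For large $L$ this violates (2) with $\nu=1$. This completes the proof of Theorem 3. ∎
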